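\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathbb M}
\newcommand{\G}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\epsilon}{\varepsilon}

\title[Invariant measures for algebraic correspondences]{Rigidity of invariant measures\\ for algebraic correspondences}
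\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-amenable algebraic correspondence on a compact Riemann surface which preserves a non-atomic probability measure is a finite lift of a Hecke correspondence on an arithmetic orbifold, or of a correspondence defined by rotations of the sphere. Nothing is assumed about the regularity of the measure or about the critical orbits. In the non-amenable case, this extends Furstenberg's lemma from groups of M\"obius maps to correspondences, and the Clozel--Ullmo characterization of Hecke correspondences from hyperbolic area to arbitrary measures. The proof has a local part, which shows that the measure is somewhere the area form of a metric of constant curvature, and a global part, which produces the lattice.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

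Fatou proposed that rational maps and Kleinian groups be studied within one theory, that of iterated algebraic correspondences \cite{Fa}. The matings of \cite{BP,BL} showed that a single correspondence can contain both a quadratic map and the modular group. Bullett, Lomonaco, Lyubich and Mukherjee \cite{BLLM} then constructed matings between parabolic rational maps of any degree $d$ and Hecke groups. These correspondences have bidegree $(d:d)$, and they are understood because they are assembled from a map and a group. Much less is known about an arbitrary correspondence of bidegree $(d:d)$, and the lack of a general theory is a recurring theme in the subject \cite{LM,LMM}.

Such a theory has to begin with a list of exceptional cases. For groups of M\"obius maps the list is given by Furstenberg's lemma \cite{Fu}: a group which preserves a probability measure on the sphere has a finite orbit or is conjugate to a group of rotations. The ergodic theory of all other groups rests on the absence of such a measure.

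When the two degrees of a correspondence differ, no measure is preserved, and the theory resembles that of rational maps \cite{DS}. For equal degrees, Dinh, Kaufmann and Wu \cite{DKW} constructed canonical measures under a hypothesis called non-weak modularity. This hypothesis fails for the matings of \cite{BP}, which Matus de la Parra \cite{Ma} treated using their special structure. Bella\"iche \cite{Be} conjectured that the conclusion of \cite{DKW} holds for every correspondence with an infinite orbit. As we recall in Section~\ref{gap_sec}, the only obstruction to the method of \cite{DKW} is a probability measure preserved by all branches. What is missing is therefore an analogue of Furstenberg's lemma.

The list must now include the Hecke correspondences on modular and Shimura curves. Clozel and Ullmo \cite{CU} characterized these as the correspondences which preserve hyperbolic area; see \cite{MN} for higher dimensions. There the measure is given in advance. An arbitrary preserved measure might be singular, or carried by a Cantor set or a wild continuum. In this paper we show that, for non-amenable correspondences, none of this happens.

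The proof is a study of branches close to the identity. We produce them by a pigeonhole argument which keeps control of a spectral radius; a similar device is used for Lie groups in \cite{BIS}. The passage from commutators of such maps to vector fields goes back to Ghys \cite{Gh}, Nakai \cite{Na}, and Loray and Rebelo \cite{LR}. The usual way to obtain a limiting vector field is to renormalize at a hyperbolic fixed point, and a preserved non-atomic measure has no such point in its support. We instead show that, for a singular measure, the branches near the identity would commute up to very small errors. Algebraicity enters when we pass from almost commuting to commuting.

\subsection{Statement of the main result}

Let $X$ be a compact connected Riemann surface.

\begin{definition}
A \emph{correspondence} on $X$ is a multivalued map $F=\pi_2\circ\pi_1^{-1}$, where $\Gamma$ is a compact, possibly disconnected, Riemann surface and $\pi_1,\pi_2:\Gamma\to X$ are holomorphic and non-constant on each component. We say that $F$ \emph{preserves} a finite measure $m$ if $\pi_1^*m=\pi_2^*m$, where points are pulled back with multiplicity.
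\end{definition}

A non-atomic measure is preserved precisely when every univalent branch of $F$ preserves it. The existence of a preserved probability measure forces $\deg\pi_1=\deg\pi_2$. We assume this throughout, and call the common degree $d$.

We use the following terminology.
\begin{enumerate}
\item Each $\gamma\in\Gamma$ is an \emph{edge} joining $\pi_1(\gamma)$ to $\pi_2(\gamma)$. The connected components of the resulting graph on $X$ are the \emph{orbits}.
\item An edge is \emph{ramified} if it is a critical point of $\pi_1$ or $\pi_2$. The finite set of endpoints of ramified edges is denoted by $V$.
\item $\G$ is the pseudogroup of compositions of univalent branches of $F^{\pm1}$.
\item A point is \emph{generic} if its orbit contains no point of $V$ and no isolated fixed point of an element of $\G$. The set $X_0$ of generic points has countable complement. Analytic continuation along paths in $X_0$ shows that all generic orbits are isomorphic graphs.
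\end{enumerate}

\begin{definition}
$F$ is \emph{non-amenable} if there is $\epsilon>0$ such that at least $\epsilon|A|$ edges leave every finite subset $A$ of a generic orbit.
\end{definition}

If $F$ is a finite union of M\"obius maps, this says that the group they generate is non-amenable. The matings of \cite{BLLM} are non-amenable, since their generic orbits are Cayley graphs of Hecke groups.

\begin{definition}
Let $\M$ be the round sphere or the hyperbolic plane, and let $\Lambda$ be a lattice in its group of holomorphic isometries, assumed arithmetic in the hyperbolic case. An isometry $h$ commensurating $\Lambda$ defines a correspondence on the compactification $Y$ of $\M/\Lambda$, whose graph $T_h$ is the closure of $\{(\Lambda z,\Lambda hz):z\in\M\}$. We call $F$ \emph{homogeneous} if, for some such $\M$ and $\Lambda$, there is a non-constant holomorphic map $q:X\to Y$ such that $(q\circ\pi_1,q\circ\pi_2)$ sends each component of $\Gamma$ onto some $T_h$.
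\end{definition}

In the hyperbolic case the $T_h$ are the Hecke correspondences. A homogeneous correspondence preserves the pull-back by $q$ of area. Our principal result is the converse.

\begin{mainthm}
Let $F$ be a non-amenable correspondence on a compact Riemann surface, preserving a non-atomic probability measure $m$. Then $F$ is homogeneous, and $m$ is the normalized pull-back by $q$ of spherical or hyperbolic area.
\end{mainthm}

This gives the following alternative. Its last case confirms Bella\"iche's conjecture for the correspondences concerned.

\begin{theorem}\label{alt_thm}
Let $F$ be a non-amenable correspondence of bidegree $(d:d)$. Then either $F$ preserves a probability measure on a finite orbit, or $F$ is homogeneous, or both of the following hold.
\begin{enumerate}
\item The operators $d^{-1}F^*$ and $d^{-1}F_*$ on square-integrable $(1,0)$-forms have spectral radius less than $1$. There are probability measures $\mu^\pm$ such that $d^{-n}(F^n)^*\alpha\to\mu^+$ and $d^{-n}(F^n)_*\alpha\to\mu^-$ for every smooth probability measure $\alpha$, exponentially fast on smooth test functions.
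\item There is $\chi>0$ with the following property. For Lebesgue almost every $x$, a composition $g_n$ of $n$ independently and uniformly chosen branches of $F$, starting at $x$, almost surely satisfies
\[
\limsup_{n\to\infty}\tfrac1n\log\|Dg_n(x)\|\le-\chi .
\]
\end{enumerate}
\end{theorem}

Amenable correspondences play the role of elementary groups. They include those with finite orbits and those induced by affine maps of elliptic curves. We do not classify them here.

\subsection{Organization of the paper}

In Section~\ref{near_sec} we construct non-amenable families of elements of $\G$ tending to the identity on a fixed disc. Section~\ref{calc_sec} sets up a calculus for such sequences. In Section~\ref{comm_sec} we show that if $m$ is nowhere comparable to area, then double commutators are extremely small, and in Section~\ref{reg_sec} we show that this contradicts non-amenability. Section~\ref{global_sec} completes the proof of the Main Theorem, and Section~\ref{gap_sec} proves Theorem~\ref{alt_thm}.

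In Sections~\ref{near_sec}--\ref{global_sec}, $F$ and $m$ are as in the Main Theorem. In a local coordinate we write $\D_r=\{|z|<r\}$ and $\|g\|_r=\sup_{\D_r}|g(z)-z|$. The letter $C$ denotes constants which may change from line to line.

\section{Non-amenable families near the identity}\label{near_sec}

\subsection{Random maps}

A \emph{random map} on an open set $U$ is a finitely supported probability measure $\nu$ on elements of $\G$ defined on $U$. Each such element $g$ gives an isometry $g_\#:\ell^2(U\cap X_0)\to\ell^2(X_0)$, $\delta_x\mapsto\delta_{g(x)}$. Put
\[
N_U(\nu)=\Big\|\sum_g\nu(g)\,g_\#\Big\| .
\]
These operators have non-negative entries, and so:
\begin{enumerate}
\item $N_U$ does not increase if we shrink $U$, or post-compose all the maps with one element of $\G$;
\item conditioning on an event of probability $p$ multiplies $N_U$ by at most $1/p$;
\item a product of $\ell$ independent copies of $\nu$ has $N_{U'}\le N_U(\nu)^\ell$, provided all partial products map $U'$ into $U$.
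\end{enumerate}

\begin{lemma}\label{first_lem}
For every $\epsilon>0$ there are a local coordinate, centred at a point of $\supp m$ and given by a meromorphic function on $X$, and a random map $\nu$ on $\D_{10}$, such that $N_{\D_{10}}(\nu)\le1/2$ and $\|g\|_{10}\le\epsilon$ for all $g\in\supp\nu$.
\end{lemma}

\begin{proof}
Consider the walk on $X_0$ which stays put with probability $1/2$, and otherwise crosses one of the $2d$ edges at the current point, chosen uniformly. It is reversible with respect to $m$. By non-amenability, its transition operator $P$ has norm $\rho<1$ on $\ell^2(X_0)$ \cite[\S 10]{Wo}. Choose $\delta\in(0,1)$ with $\rho e^{15\delta}<1$. Choose a neighbourhood $O$ of $V$ such that the set $O'$ of points in or adjacent to $O$ has measure less than $\delta/8$.

Modify the walk by replacing every step into $O$ with a stay, and start it from the normalized restriction of $m$ to $X\setminus O$. The modified walk is stationary and reversible. Let $g_j$ be the germ defined by its first $j$ steps, at the starting point $x$. In a smooth metric on $X$, the increments of $\log\|Dg_j(x)\|$ are bounded, and change sign when a step is reversed. Every shift-invariant event agrees almost surely with $\{x\in A\}$, for a set $A$ which the walk neither enters nor leaves. The first increment has integral zero over such an event. By the ergodic theorem, $\frac1j\log\|Dg_j(x)\|\to0$ almost surely.

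Call a path of length $n$ \emph{good} if it avoids $O$, takes at most $\delta n$ of its steps from points of $O'$, and satisfies $\big|\log\|Dg_j(x)\|\big|\le\delta n$ for all $j\le n$. For large $n$, good paths have probability at least $1/2$. Hence they have probability at least $1/2$ from some starting point $x\in X_0\cap\supp m$. The two walks differ only at points of $O'$, and there only by a factor at most $2$ in the probability of staying. So for the original walk, the good paths from $x$ have probability at least $\frac12e^{-\delta n}$.

Use a finite atlas whose coordinates are meromorphic functions. The germ $g$ of a good path extends to the disc $U$ of radius $20e^{-2\delta n}$ about $x$, and there $g'(z)/g'(x)=1+O(ne^{-\delta n})$. This follows by induction along the path, since the successive images of $U$ have diameter $O(e^{-\delta n})$ and stay at a definite distance from $V$.

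Sort the good paths according to $g(x)$ up to $e^{-4\delta n}$ and $g'(x)$ up to $e^{-2\delta n}$. There are at most $Ce^{14\delta n}$ classes, so one of them has probability at least $C^{-1}e^{-15\delta n}$. The weighted sum of the operators $g_\#$ over this class is dominated by $P^n$. Conditioning on the class therefore gives a random map with $N_U\le C\rho^ne^{15\delta n}$. Fix $g_0$ in the class and replace each $g$ by $g_0^{-1}g$. In the coordinate $e^{2\delta n}(z-x)$ these maps tend to the identity uniformly on $\D_{10}$ as $n\to\infty$.
\end{proof}

\subsection{Approaching the identity on a fixed disc}

A word is \emph{balanced} if each letter has total exponent zero. The \emph{partial products} of $s_n\cdots s_1$ are the maps $s_j\cdots s_1$.

\begin{proposition}\label{scheme_prop}
There are a coordinate as in Lemma~\ref{first_lem}, a finite set $S_0\subset\G$ with $\|s\|_{10}\le1/100$ for $s\in S_0$, numbers $L_i=L_0^{2^i}\to\infty$, and random maps $\nu_i$ on $\D_7$ with supports $S_i$, such that for all large $i$:
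\begin{enumerate}
\item $N_{\D_7}(\nu_i)\le1/2$, and $\|g\|_7\le e^{-L_i}$ for $g\in S_i$;
\item each $g\in S_i$ is a balanced word in $S_0^{\pm1}$ of length at most $L_i^9$, whose partial products $p$ satisfy $\|p\|_7\le1/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L_0$ be a large absolute constant, and take $\nu_0$ from Lemma~\ref{first_lem} with $\epsilon=e^{-L_0}$. Suppose that $\nu_i$ satisfies (1) on a disc $\D_{r_i}$, where $r_0=10$. Put $L=L_{i+1}$ and $r_{i+1}=r_i-5/L$, so that all the radii exceed $7$.

A product of $L^4$ independent copies of $\nu_i$ is defined on $\D_{r_i-1/L}$. There it is within $L^4e^{-\sqrt L}$ of the identity and has $N\le2^{-L^4}$. Specifying $CL^2$ Taylor coefficients with precision $e^{-CL}$ divides these products into $e^{CL^3}$ classes of diameter at most $e^{-2L}$ on $\D_{r_i-2/L}$. For large $i$ we also specify the total exponent of each letter. This multiplies the number of classes by at most $(2L^9+1)^{|S_0|}\le e^{L^3}$.

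Condition on the most probable class, fix $g_0$ in it, and replace each $g$ by $g_0^{-1}g$. The resulting $\nu_{i+1}$ satisfies (1) on $\D_{r_{i+1}}$, and its words are balanced for large $i$. Their length is at most $2L^4L_i^9\le L^9$. The partial products of $g_0^{-1}g$ are those of $g$, and those of $g_0$ pre-composed with $g_0^{-1}g$. Hence the bound on their displacement increases by at most $3/L$ at this step, and stays below $1/4$.
\end{proof}

We fix these data from now on. Note that $S_i$ contains a map other than the identity, and that $|S_i|\le e^{CL_i^9}$. Non-amenability will be used only through the next lemma.

\begin{lemma}\label{amen_lem}
\begin{enumerate}
\item There is no disc in $\D_5$ with a holomorphic coordinate in which, for infinitely many $i$, all the elements of $S_i$ are affine.
\item If $i$ is large and $\|g\|_1\le e^{-L_i^{10}}$ for all $g\in S_i$, then two elements of $S_i$ do not commute.
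\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B$ be a small round disc in such a coordinate. The affine group generated by $S_i$ is solvable, hence amenable. So it has a finite subset $E$ with $|E\cap g^{-1}E|\ge0.9|E|$ for all $g\in S_i$. For almost every $w\in\C$, the function
\[
f_w=\sum_{a\in E,\ a(w)\in B}|a'|\,\delta_{a(w)}
\]
is a sum over distinct generic points. Integrating with respect to area in $w$,
\[
\int\|f_w\|^2=|E|\area(B),\qquad
\int\langle g_\#f_w,f_w\rangle\ge0.9\,|E|\,|g'|\area(B\cap g^{-1}B).
\]
For large $i$ this gives $N_B(\nu_i)\ge0.8$, a contradiction.

(2) Suppose that $S_i=\{g_1,\dots,g_k\}$ consists of commuting maps. By the three circles theorem $\|g_j\|_2\le e^{-L_i^{10}/C}$, so products of $10k$ of them barely move the points of $\D_1$. Fix a generic $z_0\in\D_{1/2}$. Let $f(z)^2$ be the number of $(n_1,\dots,n_k)\in\{0,\dots,9\}^k$ with $g_1^{n_1}\cdots g_k^{n_k}(z_0)=z$. The product $f(z)f(g_jz)$ is at least the number of these tuples having $n_j\le8$. Thus $\langle(g_j)_\#f,f\rangle\ge0.9\|f\|^2$ for each $j$, again a contradiction.
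\end{proof}

\section{An asymptotic calculus}\label{calc_sec}

We shall use two standard consequences of Jensen's formula and Cartan's lemma \cite[Chapter I]{Le}. Let $f$ be holomorphic on a disc $D$, with $|f|\le1$. Suppose that $\sup|f|\ge\tau$ on a given subdisc, where $\tau\le1/2$. Let $K\subset D$ be compact, and let $\epsilon>0$. Then there is $C$, independent of $f$ and $\tau$, such that:
\begin{enumerate}
\item[(C1)] the set $Z$ of zeros of $f$ in a fixed neighbourhood of $K$ has at most $C\log(1/\tau)$ points, counted with multiplicity, and on $K$
\[
|f'/f|\le C\log(1/\tau)\big/\min\big(1,\dist(z,Z)\big);
\]
\item[(C2)] $|f|\ge\tau^C$ on $K$, outside a union of discs whose radii sum to $\epsilon$.
\end{enumerate}

Fix a sequence $\tau=(\tau_k)$ of positive numbers tending to $0$, the \emph{scale}, and a non-principal ultrafilter on the indices. Assertions about sequences are meant to hold on a set of indices in the ultrafilter, and we suppress the index.

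Consider sequences $f$ of functions such that, for each compact $K\subset D$, $f$ is holomorphic near $K$. Call $f$ \emph{moderate} if for each $K$ we have $\sup_K|f|\le\tau^{-C}$ for some $C$. Call it \emph{negligible} if $\sup_K|f|\le\tau^C$ for every $K$ and $C$. By the three circles theorem, a moderate sequence which is negligible on a fixed subdisc is negligible on $D$.

Let $\cO=\cO(D)$ be the ring of moderate sequences modulo negligible ones. Its constants form a field $\K=\K_\R\oplus i\K_\R$, where $\K_\R$ is Robinson's field of asymptotic numbers. If $g\neq0$ in $\cO$, then by (C2) there is a circle of definite radius on which $1/g$ is moderate. Working on this circle, we see that $fg=0$ implies $f=0$, and that $f'g=fg'$ implies $f\in\K g$. Consequently $\cO$ is an integral domain, and $\K$-linearly independent elements have non-zero Wronskian.

We regard elements of $\cO$ as vector fields, with bracket $[\xi,\eta]=\xi\eta'-\xi'\eta$ and pull-back $a^*\eta=(\eta\circ a)/a'$. A sequence $g$ of univalent maps is \emph{infinitesimal} if it tends to the identity locally uniformly on $D$. It is \emph{small} if, on each compact set, $g-\id=O(\tau^\theta)$ for some $\theta>0$. We identify maps whose difference is negligible. The infinitesimal maps then form a group, which acts on $\cO$.

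\begin{lemma}\label{log_lem}
Every small map $g\ne\id$ has a logarithm $\log g\in\cO$, of the form $(g-\id)(1+o(1))$, with the following properties.
\begin{enumerate}
\item If $a$ is univalent, with $|a'|$ bounded above and below, then $\log(a^{-1}ga)=a^*\log g$ on any subdisc where both sides are defined. There $a$ commutes with $g$ if and only if it fixes $\log g$.
\item $g$ fixes $\eta\in\cO$ if and only if $\eta\in\K\log g$.
\end{enumerate}
In particular, two small maps commute if and only if their logarithms are proportional.
\end{lemma}

\begin{proof}
Let $\Theta f=f\circ g$. By Cauchy's estimates, each application of $\Theta-1$ gains a factor $\tau^\theta$. Modulo any fixed power of $\tau$, it is therefore a nilpotent differential operator, and the formal identities between exponential and logarithm apply. Thus $\log\Theta$ is a derivation $\zeta\,d/dz$, where
\[
\zeta=\sum_{n\ge1}\frac{(-1)^{n-1}}{n}(\Theta-1)^n\,\id ,
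\]
the series being truncated at an order which tends to infinity slowly. Moreover $\Theta=\exp(\zeta\,d/dz)$ and $g^*=\exp(\operatorname{ad}\zeta)$. Set $\log g=\zeta$. The $n$-th term is $(g-\id)\,O(\tau^{(n-1)\theta})$, which gives the stated form.

The derivation $\log\Theta$ is natural under conjugation and determines $g$, which proves (1). Finally, $g^*\eta=\eta$ if and only if $[\zeta,\eta]=0$, that is, if and only if $\eta\in\K\zeta$.
\end{proof}

We say that a sequence of functions $\xi$ is \emph{nearly constant} on $D$ if $\xi/\xi(z_0)\to1$ locally uniformly, where $z_0$ is the centre of $D$.

\begin{lemma}\label{heis_lem}
Let $a,b$ be infinitesimal. Suppose that their commutator $w$ is small and different from the identity, and that $w-\id$ is nearly constant. Then $a$ and $b$ do not both fix $\log w$.
\end{lemma}

\begin{proof}
The field $\zeta=\log w$ is nearly constant and $1/\zeta$ is moderate. So $\Phi=z_0+\zeta(z_0)\int_{z_0}^zdz/\zeta$ is an infinitesimal change of coordinate. Maps which fix $\zeta$ are translations in this coordinate, and hence commute.
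\end{proof}

\section{Double commutators and singular measures}\label{comm_sec}

We call $m$ \emph{regular} on a disc if $C^{-1}\area\le m\le C\area$ there, for some $C$.

\subsection{Rotations and translations at all scales}

The first lemma is in the spirit of the Solovay--Kitaev argument. Put $\lambda_0=e^{i/10}$ and $\theta=|1-\lambda_0|<1/10$.

\begin{lemma}\label{zoom_lem}
There is $\epsilon>0$ with the following property. Suppose that, in a coordinate centred at a point of $\supp m$, two elements $s,t\in\G$ are defined on $\D_{1/\epsilon}$ and are within $\epsilon$ of $z\mapsto\lambda_0z$ and $z\mapsto z+1$ respectively. Then $m$ is regular on $\D_{1/2}$.
\end{lemma}

\begin{proof}
The map $s$ has a fixed point near $0$, with multiplier $\lambda$ near $\lambda_0$. The map $tst^{-1}$ has a fixed point near $1$ with the same multiplier. By a \emph{pair of type} $(p,r,R)$ we mean two elements of $\G$, defined on $B(p,R)$, which have fixed points $p,\tilde p$ of multiplier $\lambda$ with $|p-\tilde p|=r$. We start with a pair for which $p\approx0$, $r\approx1$ and $r/R=O(\epsilon)$.

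\emph{The model.} Let $A(z)=\lambda_0z$ and $\tilde A(z)=\lambda_0(z-1)+1$. Then $\tilde AA^{-1}$ is the translation by $1-\lambda_0$. Taking repeated commutators with $A$, we obtain the translation by $(1-\lambda_0)^n$ as a word $w_n$ of length at most $2^{n+1}$. Conjugating by boundedly many powers of $A$ gives translations of this size in a $\frac1{10}$-dense set of directions. By successive approximation, every translation of size at most $10$ is within $\theta^J$ of a translation given by a word of length at most $C2^J$.

\emph{One step.} Fix $J$, and then take $\epsilon$ small depending on $J$. Consider a pair of type $(p,r,R)$ with $r/R=O(\epsilon)$. By Koebe's theorem, each of its maps and their inverses multiplies the distance from its fixed point by at most $|\lambda|^{\pm1}(1+C|z-p|/R+Cr/R)$. Hence a word of length $\ell\le C2^J$ is defined on $B(p,R/C\ell)$.

In the coordinate $(z-p)/(\tilde p-p)$, such a word is as close as we please to the same word in $A,\tilde A$ on the disc of radius $100$. If the model word is a translation, its total exponent is zero. Its derivative on $B(p,100r)$ is then $1+O(r/R)$.

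Given $y\in B(p,10r)$, choose a translation word $w$ carrying $p$ to within $2\theta^Jr$ of $y$. Conjugate the first map of the pair by $w$ and by $ww_J$. This gives a pair of type $(p',r',R')$ with
\[
\tfrac12\theta^Jr\le r'\le2\theta^Jr,\qquad |p'-y|\le4r',\qquad R'=R/(C2^J).
\]
Since $\theta<1/10$, we may fix $J$ so that $r'/R'\le\frac12r/R$.

\emph{Comparison of measures.} Let $y,y'\in\D_{3/4}$. Iterating, we obtain pairs of type $(p_n,r_n,R_n)$ with $|p_n-y|\le4r_n$ and $r_n/R_n=O(2^{-n}\epsilon)$. Put $y_0=y'$. If $|y_n-y|\le4r_n$, a translation word in the $n$-th pair sends $y_n$ to a point $y_{n+1}$ with $|y_{n+1}-y|\le4r_{n+1}$. The derivatives of these words are $1+O(2^{-n}\epsilon)$, so the composition of the first $n$ of them maps $B(y',r_n)$ into $B(y,6r_n)$. The ratios $r_{n+1}/r_n$ are bounded below. Therefore
\[
m(B(y',r))\le m(B(y,Cr))\qquad\text{for all } y,y'\in\D_{3/4}\text{ and all small }r .
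\]
Integrating in $y$ with respect to area gives $m(B(y',r))\le Cr^2$. Integrating in $y'$ gives $m(B(y,r))\ge r^2m(\D_{1/2})/C$. Hence $m$ is regular on $\D_{1/2}$.
\end{proof}

\subsection{Double commutators}

We return to the coordinate of Proposition~\ref{scheme_prop}, and consider the following hypothesis:
\begin{equation}\label{sing}
m\text{ is not regular on any disc contained in }\D_4 .\tag{S}
\end{equation}

\begin{proposition}\label{double_prop}
Assume \eqref{sing}. Let $c_1,\dots,c_4$ be sequences in $\G$ which are small on $\D_4$ for some scale $\tau$. Then $[[c_1,c_2],[c_3,c_4]]-\id$ is negligible.
\end{proposition}

\begin{proof}
Suppose not, and let $T$ be the group of small maps generated by the $c_i$.

\emph{Step 1: $T$ is not solvable.} Otherwise, take $g\ne\id$ in the last non-trivial derived subgroup, and put $\zeta=\log g$. All conjugates of $g$ commute with $g$, so $T$ preserves the line $\K\zeta$. The commutator subgroup then fixes $\zeta$, and is abelian by Lemma~\ref{log_lem}. This is contrary to our assumption.

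Say that elements of $T$ have \emph{depth} $0$, and that a commutator of two expressions of depth $j$ has depth $j+1$. For every $j\ge5$ there is an expression $c\neq\id$ of depth $j$. All its subexpressions are also different from the identity.

\emph{Step 2: moving to a small disc.} Fix $j$ and $c$. Apply (C1) to $c-\id$ and to $w-\id$, for each subexpression $w$ of depth $2$. We obtain a set $Z$ of at most $M=C\log(1/\tau)$ points such that all these functions have logarithmic derivative at most $M/\min(1,\dist(z,Z))$ on $\D_2$.

Let $\epsilon$ be a positive power of $\tau$ bounding each $c_i-\id$ and its derivative on $\D_2$. Since $m$ has no atoms, we can choose $x\in\D_1\cap\supp m$ with $\delta_0=\max_i|c_i(x)-x|>0$. Iterate a map attaining this maximum $n=\lfloor\epsilon^{-1/2}\rfloor$ times. Each step equals the first up to a factor $1+O(\epsilon^{1/2})$. So one of the resulting points, say $y\in\supp m$, is at distance at least $n\delta_0/10M$ from $Z$.

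On the disc of radius $n\delta_0/10M^3$ about $y$, the $c_i$ move points by at most $2\delta_0$, and $M^3/n\to0$. Rescale this disc to $\D_2$. Then the elements of $T$ are infinitesimal, and $c-\id$ and the functions $w-\id$ are nearly constant.

Let $\sigma$ be the largest of the numbers $|w(0)|$. The size of a commutator is at most a constant times the product of the sizes, on a slightly smaller disc. Hence $\|c\|_1\le C_j\sigma^{2^{j-2}}\le\sigma^j$.

Now let $j\to\infty$, choosing for each $j$ one index at which all the above error terms are less than $1/j$. We obtain coordinates centred at points of $\supp m$ and, on $\D_1$, sequences in $\G$ with these properties:
\begin{itemize}
\item $a_1,\dots,a_4$ are infinitesimal;
\item $w=[[a_1,a_2],[a_3,a_4]]$ has $w-\id$ nearly constant, and $|w(0)|=\sigma\to0$;
\item $c-\id$ is nearly constant, and $0<\delta:=|c(0)|\le\sigma^j$.
\end{itemize}
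From now on the scale is $\sigma$, so that $\delta$ is negligible. Pass to the coordinate $\delta\int_0^zdz/(c(z)-z)$, which tends to a rotation. Then $c(z)=z+\delta+O(\delta^2)$. Thus real translations of size at most $1/2$ are realized by powers of $c$, up to negligible errors.

\emph{Step 3: a space of vector fields.} Let $H$ be the group generated by the $a_i$ and the infinitesimal real translations. Let $\cV$ be the $\K_\R$-span of the fields $a^*1=1/a'$, for $a\in H$. This space is $H$-invariant. We claim that $\dim\cV\ge3$.

If not, either $\cV\subset\K$, or $\cV$ is spanned by $1$ and a field $\eta$ with $[1,\eta]\ne0$. Accordingly, $H$ preserves the line $\K$ or the line $\K[1,\eta]$. In both cases the commutators in $H$ fix a field $\zeta\ne0$. Since $w$ is small and fixes $\zeta$, we have $\zeta\in\K\log w$. So $[a_1,a_2]$ and $[a_3,a_4]$ fix $\log w$, contradicting Lemma~\ref{heis_lem}.

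Take a three-dimensional subspace of $\cV$, and a $\K$-basis of its complex span. The Wronskian of this basis is non-zero, so by (C2) it is non-negligible at some real point $y\in[0,1/2]$. A non-zero element of our subspace vanishes at $y$, because $\K$ has dimension two over $\K_\R$. By the choice of $y$, it vanishes to order at most two. Replacing it by its derivative if necessary, we get a field $\eta$ with $\eta(y)=0$ and $\eta'(y)\ne0$ in $\K$.

\emph{Step 4: realizing $\eta$.} If $\xi=\sum u_l/b_l'\in\cV$, with $b_l\in H$ and $u_l\in\K_\R$, and $t$ is a high power of $\sigma$, then the composition of the maps $b_l^{-1}\circ(z+tu_l)\circ b_l$ equals $z+t\xi+O(t^2\sigma^{-C})$. Since $\cV$ is invariant under real translations, the derivative of an element of $\cV$ can be approximated to any order by difference quotients in $\cV$. So for every $A$ there are a high power $t$ of $\sigma$ and a sequence $g$ in $\G$ with
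\[
g=\id+t\big(\eta+O(\sigma^A)\big).
\]

The orbit of $0$ under $c$ contains a point of $\supp m$ at negligible distance from $y$. Rescale about this point by a power of $\sigma$ high enough that $\eta$ becomes $\eta'(y)(z+o(1))$, and then take $A$ large. Let $u$ be the limit of $\eta'(y)/|\eta'(y)|$. In the new coordinate, suitable powers of $g$ converge locally uniformly on $\C$ to $e^{su}z$, for any prescribed real $s$. Suitable powers of $c$ converge to $z+1$.

If $\re u\ne0$, some element of $\G$ maps $\D_1$ into $\D_{1/2}$. The images of $\D_1$ under its iterates shrink to a point and all have the same positive measure, which produces an atom. So $u=\pm i$. Lemma~\ref{zoom_lem} now contradicts \eqref{sing}.
\end{proof}

\section{Regularity of the measure}\label{reg_sec}

A word in $S_0^{\pm1}$ is \emph{admissible} if it is balanced and its partial products $p$ satisfy $\|p\|_5\le1/2$. For large $i$, the elements of $S_i$ and their commutators are admissible.

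\begin{proposition}\label{almost_prop}
Assume \eqref{sing}. For every $A$ there is $\tau_0>0$ with the following property. If $a,c$ are admissible words of length at most $1/\tau$, where $0<\tau=\|c\|_1\le\tau_0$, then
\[
|a\circ c-c\circ a|\le\tau^A\quad\text{on }\D_2 .
\]
\end{proposition}

\begin{proof}
Consider sequences $a,c$ of such words with $\tau\to0$, and take $\tau$ as the scale. By the three circles theorem, $c$ is small on $\D_5$.

If $c$ commutes with $s^{-1}cs$ for all $s\in S_0$, put $w=c$. Otherwise let $w\ne\id$ be one of the commutators $[c,s^{-1}cs]$. In both cases $w$ commutes with $s^{-1}ws$ for all $s\in S_0$; in the second case this is Proposition~\ref{double_prop}. Hence $\zeta=\log w$ satisfies
\[
s^*\zeta=\alpha(s)\zeta\quad\text{in }\cO(\D_4),\qquad\alpha(s)\in\K^\times .
\]

Choose representatives, and extend $\alpha$ multiplicatively to words. For a partial product $p$ of an admissible word, write $p^*\zeta=\alpha(p)(\zeta+E_p)$ on $\D_3$. If $s$ is the next letter, then
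\[
E_{sp}=E_p+p^*\big(s^*\zeta-\alpha(s)\zeta\big)\big/\alpha(sp).
\]
We have $\D_2\subset p(\D_3)\subset\D_{7/2}$ and $|p'-1|\le1/2$ on $\D_3$. So $\sup_{\D_3}|p^*\zeta|\ge\tau^C$, uniformly in $p$. As long as $\sup|E_p|\le\frac12\sup|\zeta|$ on $\D_3$, it follows that $|\alpha(sp)|\ge\tau^C$, and the increment $E_{sp}-E_p$ is uniformly negligible. There are at most $1/\tau$ increments. By induction, all the $E_p$ are negligible.

A balanced word has $\alpha=1$, so $a$ and $c$ both fix $\zeta$. By Lemma~\ref{log_lem}, $\zeta$ is proportional to $\log c$, and $a$ commutes with $c$ up to a negligible error. As the sequences were arbitrary, the proposition follows.
\end{proof}

\begin{theorem}\label{reg_thm}
The measure $m$ is regular on some disc in $\D_4$.
\end{theorem}

\begin{proof}
Assume \eqref{sing}, and put $v(g)=\log(1/\|g\|_1)$. Every $g\in S_i$ has $v(g)\ge L_i$. There are two cases.

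\smallskip
\emph{Case 1: for infinitely many $i$, every $g\in S_i$ has $v(g)\ge L_i^{10}$.} For these $i$, Lemma~\ref{amen_lem}(2) gives $a,b\in S_i$ with $c=[a,b]\ne\id$. Take $\tau=\|c\|_1$ as the scale. By the three circles theorem, $\tau$, $\|a\|_5$ and $\|b\|_5$ are at most $e^{-L_i^{10}/C}$. By Proposition~\ref{almost_prop}, $a$ and $b$ commute with $c$ up to negligible errors.

The map $c$ is a composition of at most $CL_i^9$ branches of $F^{\pm1}$, and our coordinate is a meromorphic function on $X$. So $\xi=c-\id$ is a branch of a meromorphic function of degree at most $M=e^{CL_i^9}$ on a compact curve. Either $\xi$ is constant, or it takes each value at most $M$ times. If $\xi$ has no zero in $B(z,r)$, then
\[
|\xi'(z)/\xi(z)|\le CM/r .
\]
Indeed, otherwise Bloch's theorem would give a disc of radius $\pi(M+1)$ in the image of $\log\xi$.

By (C2), we can choose $z_0\in\D_1$ with $|\xi(z_0)|\ge\tau^C$, at distance at least $1/CM$ from the zeros of $\xi$. Rescale $B(z_0,M^{-3})$ to the unit disc. Since $\log M=o(L_i^{10})$, the maps $a,b$ are still infinitesimal and $c$ is still small. Also $c\ne\id$, and $c-\id$ is now nearly constant. But $a$ and $b$ fix $\log c$, contradicting Lemma~\ref{heis_lem}.

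\smallskip
\emph{Case 2: for all large $i$, some $g\in S_i$ has $v(g)<L_i^{10}$.} Choose such an element $c_n\in S_{5n}$. Put $v_n=v(c_n)$, $\tau_n=e^{-v_n}$ and $\xi_n=c_n-\id$. Then
\[
v_n^3\le v_{n+1}\le v_n^{320},\qquad |\xi_n|\le e^{-v_n/C}\text{ on }\D_5 .
\]
We shall show that the $\xi_n$, suitably normalized, converge.

Let $Z_n$ be the set of zeros of $\xi_n$ in $\D_3$; it has at most $Cv_n$ points. Call $z\in\D_2$ \emph{$n$-clear} if its distance from $Z_n\cup Z_{n+1}$ is at least $v_{n+1}^{-3}$. Near such a point, (C1) bounds the logarithmic derivatives of $\xi_n$ and $\xi_{n+1}$ by $Cv_{n+1}^4$.

We also use the following consequence of the minimum principle. If $|f|\ge\epsilon$ on the boundary of a disc in $\D_3$, and $f$ has $N$ zeros inside, then
\begin{equation}\label{min}
|f(z)|\ge\epsilon\,(r/6)^N
\end{equation}
at the points of the disc at distance at least $r$ from these zeros. Together with (C2), this gives $|\xi_n|\ge\tau_{n+1}$ at $n$-clear points.

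Apply Proposition~\ref{almost_prop} to the identity
\[
c_{n+1}\circ c_n-c_n\circ c_{n+1}
=\big[\xi_{n+1}(z+\xi_n)-\xi_{n+1}(z)\big]-\big[\xi_n(z+\xi_{n+1})-\xi_n(z)\big].
\]
Expand to first order and divide by $\xi_n\xi_{n+1}$. We find that, for any fixed $A$ and all large $n$,
\begin{equation}\label{logder}
\Big|\frac{\xi_{n+1}'}{\xi_{n+1}}-\frac{\xi_n'}{\xi_n}\Big|\le e^{-v_n/C}
\quad\text{at $n$-clear points where }|\xi_{n+1}|\ge\tau_{n+1}^A .
\end{equation}

By (C2), there is a circle about $0$, with radius between $3/2$ and $2$, on which \eqref{logder} applies. By the argument principle, $\xi_{n+1}$ has as many zeros inside this circle as $\xi_n$, hence at most $Cv_n$. Now \eqref{min} shows that $|\xi_{n+1}|\ge\tau_{n+1}^C$ at every $n$-clear point of $\D_1$. So \eqref{logder} holds at all such points.

The radii of the circles about $0$ which contain a point that is not $n$-clear form a set of length $O(v_{n+1}^{-2})$. These lengths are summable. So there is $r\in(1/2,1)$ such that the circle $|z|=r$ is $n$-clear for all large $n$. By \eqref{logder}, the functions $\xi_n/\xi_n(r)$ converge uniformly on this circle. They therefore converge on $\D_r$, to a holomorphic function $\xi\not\equiv0$.

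Fix $a\in S_j$, with $j$ large. Apply Proposition~\ref{almost_prop} to $a$ and $c_n$, divide by $\xi_n(r)$, and let $n\to\infty$. As $|\xi_n(r)|\ge\tau_n^C$, we obtain $\xi\circ a=a'\xi$ on $\D_{1/4}$. On a disc where $\xi\ne0$, all the elements of $S_j$ are thus translations in the coordinate $\int dz/\xi$, for all large $j$. This contradicts Lemma~\ref{amen_lem}(1).
\end{proof}

\section{From a regular measure to a lattice}\label{global_sec}

\subsection{Constant curvature}

\begin{proposition}\label{curv_prop}
There is a disc $B\subset\D_4$ on which $m$ is the area form of a smooth conformal metric of constant non-zero curvature. Every continuous function on $B$ which is constant on orbits is constant.
\end{proposition}

\begin{proof}
Take concentric discs $B''\Subset B'\Subset B_0$, with $m$ regular on $B_0$. Any element of $\G$ mapping $B'$ into $B_0$ preserves $m$, and so has derivative bounded by a fixed constant.

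Choose $h_i\in S_i\setminus\{\id\}$ and a small $\epsilon>0$. As long as the powers $h_i^n$ stay within $2\epsilon$ of the identity on $B'$, we have on $B''$
\begin{equation}\label{power}
h_i^n(z)-z=\sum_{l<n}\big(h_i^l(h_i(z))-h_i^l(z)\big)=n\,(h_i(z)-z)\,(1+O(\epsilon)).
\end{equation}
So there is a first $n_i$ with $\sup_{B'}|h_i^{n_i}-\id|\ge\epsilon$, and $n_i\to\infty$. The maps $h_i^{n_i}$ are uniformly Lipschitz on $B'$. A subsequence converges uniformly on $B'$ to a holomorphic map other than the identity. By \eqref{power}, a further subsequence of $n_i(h_i-\id)$ converges on $B''$ to a field $\xi\not\equiv0$. The flow of $\xi$ is a limit of powers of the $h_i$. It therefore preserves $m$ and every continuous function which is constant on orbits.

Pass to a smaller disc and a coordinate in which $\xi=1$. There the density $\omega$ of $m$ depends only on $y=\im z$. By Lemma~\ref{amen_lem}(1), there are $g\in S_i$, with $i$ arbitrarily large, which are not affine. For such a $g$, the field $\eta=g^*1=1/g'$ has the same invariance properties as $\xi$, and $\im\eta\ne0$ on some subdisc $B$. The invariance of $m$ under $\eta$ reads
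\[
(\im\eta)\,\partial_y\omega+2(\re\eta')\,\omega=0,
\]
so $\omega$ is smooth on $B$. The two flows are transverse on $B$, and are isometries of $\omega|dz|^2$. Hence the curvature is constant, and so is every continuous function which is constant on orbits.

If the curvature were zero, the elements of $S_i$ would be affine in a flat coordinate. This is excluded by Lemma~\ref{amen_lem}(1).
\end{proof}

\subsection{Completeness and cone points}

Multiply $m$ by a constant so that the curvature is $\pm1$, and let $\M$ be the corresponding model surface. Let $\Omega$ be the union of the orbits which meet $B$. It is open. Transporting the metric along edges, we see that $m|_\Omega$ is the area form of a metric for which the branches of $F$ are local isometries. Near each point $p\in\Omega$, this metric is pulled back from $\M$ by $z\mapsto z^\vartheta$ in suitable coordinates, where $\vartheta=\vartheta(p)$ is a positive rational number. The \emph{cone points}, where $\vartheta\ne1$, form a discrete subset $\Sigma$ of $\Omega$.

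\begin{lemma}\label{complete_lem}
The metric on $\Omega$ is complete, and $\Sigma$ is finite.
\end{lemma}

\begin{proof}
Let $R(x)$ be the infimum of the lengths of the paths from $x$ which leave every compact subset of $\Omega$. Over $\Omega$, the maps $\pi_1,\pi_2$ are proper and pull the metric back to the same metric. Lifting paths, we see that $R$ is constant on orbits. If $R$ were finite on $B$, it would be continuous, hence constant by Proposition~\ref{curv_prop}. This is impossible, since $R$ decreases along nearly shortest paths. So $R=\infty$ on $B$, and therefore on $\Omega$.

The closed $1$-neighbourhood $K$ of $V\cap\Omega$ is now compact. For $p\in\Sigma$, let $r(p)>0$ be the minimum of $1$ and the lengths of the non-constant geodesic segments from $p$ to $\Sigma$. Suppose that $p\notin K$ and that $p'$ is adjacent to $p$. Segments from $p$ of length less than $1$ avoid $V$, and so are carried to segments from $p'$. Thus $\vartheta(p')=\vartheta(p)$ and $r(p')\le r(p)$.

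Follow a path of edges from $p$ to $B$. It must enter $K$, and it does so at a cone point. Since $K\cap\Sigma$ is finite, $\vartheta$ takes finitely many values and $r\ge r_0>0$ on $\Sigma$. The balls of radius $r_0/2$ about the cone points are disjoint. They are standard cones, because a first self-contact would give a geodesic loop shorter than $r_0$. Their areas are thus bounded below, while $m$ is finite.
\end{proof}

\subsection{The holonomy is discrete}

Let $\phi_0:(\M,o)\to B$ be a germ of holomorphic isometry. By completeness, $\phi_0$ can be continued along paths in $\M$, with algebraic branch points where it passes through $\Sigma$.

\begin{lemma}\label{finite_lem}
The analytic continuation of $\phi_0$ over $\M$ is finitely valued.
\end{lemma}

\begin{proof}
Let $\cW$ be the set of germs $g\circ\phi_0$ with $g\in\G$. Let $E\subset\M$ be the countable set of points at which some continuation of one of these germs takes a non-generic value. We may assume that $o\notin E$. Then $\cW$ is a copy of a generic orbit, and we regard it as a graph.

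At a cone point $p$, consider the rotations $z\mapsto e^{2\pi ik/\vartheta(p)}z$, $k\in\mathbb Z$. A path of edges from $p$ to $B$ gives a multivalued local isometry $z\mapsto z^{\vartheta(p)}$. Each of these rotations is one determination of it followed by the inverse of another. As $\Sigma$ is finite, there is $M_0$ such that all these rotations are, near generic points, compositions of at most $M_0$ branches of $F^{\pm1}$.

Let $\gamma$ be a piecewise smooth path from $o$ to a point $y\in\M$, avoiding $E$ except possibly at $y$. For $\phi\in\cW$, define $T_\gamma\phi$ by continuing $\phi$ along $\gamma$ until very close to $y$, turning once around $y$, and returning along $\gamma$. The turn either does nothing, or post-composes with one of the above rotations. The same loop serves for any finite set of germs. So $T_\gamma$ is an automorphism of the graph $\cW$, and every power of $T_\gamma$ moves every vertex by at most $M_0$.

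Let $\mathcal T$ be the set of all automorphisms with this last property. It is closed under powers and conjugation. We show that the group it generates has finite orbits, by the argument of Dicman's lemma in group theory. Let $M_1$ be the number of vertices within distance $M_0$ of $\phi_0$. Suppose that $\psi=T_n\cdots T_1\phi_0$, with $T_l\in\mathcal T$ and $n$ minimal. If $n>M_1$, then $T_i\phi_0=T_j\phi_0$ for some $i<j$. By conjugating the other factors, we can move $T_j$ and $T_i$ to the right end of the product. Since $T_jT_i\phi_0=T_j^2\phi_0$, this shortens the product. Hence $n\le M_1$, and the orbit $\cW_0$ of $\phi_0$ is finite.

The germs in $\cW_0$ together define a germ of map from $\M$ to a symmetric power of $X$. The first obstruction to continuing it along a path would be an algebraic branch point. Such a point can be reached by a nearby path $\gamma$ avoiding $E$, and there is no branching because $T_\gamma$ preserves $\cW_0$. As $\M$ is simply connected, this germ extends to a single-valued map on $\M$.
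\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\Omega_0$ be the component of $\Omega$ containing $B$. Let $\Lambda$ be the holonomy group of the metric on $\Omega_0\setminus\Sigma$, in the developing chart $\phi_0^{-1}$. For $\lambda\in\Lambda$ close to the identity, the germs $\phi_0\circ\lambda$ at $o$ are distinct continuations of $\phi_0$. By Lemma~\ref{finite_lem}, $\Lambda$ is discrete.

The developing map therefore descends to a holomorphic map $q:\Omega_0\to\M/\Lambda$, whose local inverses are the continuations of $\phi_0$. So $q$ is a branched covering of finite degree, and it pulls back area to $m$. In particular $\Lambda$ is a lattice. Since $q$ has finitely many critical points, $\Omega_0$ is conformally a compact surface with finitely many punctures. Its inclusion in $X$ extends over the punctures to an isomorphism. Thus $X\setminus\Omega_0$ is finite, $q$ extends to $X$, and $m$ is the pull-back of area on all of $X$.

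In developing charts, a branch of $F$ is an isometry $h$ of $\M$. Remove finitely many points from the corresponding component of $\Gamma$, so that $\pi_1$ and $\pi_2$ become finite coverings. Its holonomy groups, computed through $\pi_1$ and through $\pi_2$, have finite index in $\Lambda$ and are conjugate by $h$. So $h$ commensurates $\Lambda$, and the component is mapped onto $T_h$.

Finally, the elements of $S_i$ give non-trivial isometries which commensurate $\Lambda$ and tend to the identity. Hence $\Lambda$ has infinite index in its commensurator. In the hyperbolic case, Margulis's theorem \cite[Chapter IX]{Mar} states that such a lattice is arithmetic.
\end{proof}

\section{The spectral gap}\label{gap_sec}

\begin{lemma}\label{atom_lem}
If a preserved finite measure has an atom, then the orbit of that atom is finite.
\end{lemma}

\begin{proof}
For an edge $\gamma$ with local degrees $e_1,e_2$, we have
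\[
e_1\,m(\{\pi_1\gamma\})=e_2\,m(\{\pi_2\gamma\}).
\]
So every point of the orbit is an atom, and the mass is constant along unramified edges. Deleting the ramified edges cuts the orbit into finitely many pieces. Each piece is finite, since its points have equal mass.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alt_thm}]
Suppose that neither of the first two alternatives holds. By Lemma~\ref{atom_lem} and the Main Theorem, $F$ preserves no probability measure. The remainder of the argument adapts \cite[\S 3]{DKW}.

The operators $U_j=d^{-1/2}\pi_j^*$ are isometries on square-integrable $(1,0)$-forms, and $T=U_1^*U_2$ equals $d^{-1}F^*$. Suppose that $T$ has spectral radius $1$. Then it has an approximate eigenvalue $u$ of modulus $1$, so there are unit vectors $\phi_n$ with $\|U_2\phi_n-uU_1\phi_n\|\to0$. Hence $\pi_1^*|\phi_n|^2-\pi_2^*|\phi_n|^2\to0$ in mass. Any weak limit of the probability measures $|\phi_n|^2$ is preserved by $F$, a contradiction.

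The operator $d^{-1}F^*$ on functions commutes with $\partial$, fixes constants, and is bounded on $W^{1,2}$ \cite[\S 2]{DKW}. For a smooth real function $\varphi$, the Poincar\'e inequality shows that $d^{-n}(F^n)^*\varphi$ is exponentially close to its mean in $W^{1,2}$. Consecutive means are then exponentially close to each other. Their limit is a positive linear functional of $\varphi$, and defines $\mu^-$. Applying the same argument to $F^{-1}$ gives $\mu^+$, and proves (1).

The spectral radius argument applies without change to square-integrable half-densities. In a smooth metric, the operator is then
\[
T\varphi(x)=\frac1d\sum_g\|Dg(x)\|\,\varphi(g(x)),
\]
where the sum is over the branches of $F$ at $x$. So for some $\chi>0$,
\[
\int_X\mathbb E\,\|Dg_n(x)\|\,dx=\langle T^n1,1\rangle\le Ce^{-2\chi n}.
\]
Statement (2) follows from the Borel--Cantelli lemma.
\end{proof}

We end by locating the matings of \cite{BLLM} in this alternative. On their tiling set an infinite group acts properly discontinuously, so a finite preserved measure gives this open set no mass. In particular they are not homogeneous. A finite orbit would meet one of the two copies of the filled Julia set in a totally ramified cycle of the rational map. The mass of a preserved measure would change by the factor $d$ at each step around this cycle, which is impossible. These matings therefore satisfy (1) and (2) of Theorem~\ref{alt_thm} in every degree.

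\end{document}
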